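\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\d}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Parallelizable symplectic manifolds]{Closed symplectic manifolds with trivial tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
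By a theorem of Yau, a compact K\"ahler manifold whose Chern classes vanish is finitely covered by a torus. We show that for symplectic manifolds the vanishing of the Chern classes imposes no restriction on the fundamental group. In every even dimension at least $28$, every finitely presented group is the fundamental group of a closed symplectic manifold whose tangent bundle is trivial as a complex vector bundle. In particular, there are simply connected examples. The manifolds we construct have zero minimal volume.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The tangent bundle of a symplectic manifold is a complex vector bundle, well defined up to isomorphism. This paper is about closed symplectic manifolds for which this bundle is trivial.

In the K\"ahler case these manifolds are well understood. It follows from Yau's solution of the Calabi conjecture \cite{Yau} that a compact K\"ahler manifold with $c_1=0$ and $c_2=0$ in real cohomology is finitely covered by a torus. The standard non-K\"ahler examples, such as the Kodaira--Thurston manifold \cite{Th} and the other symplectic nilmanifolds, are also aspherical. In dimension four, $c_2=0$ means that the Euler characteristic vanishes, and this forces the fundamental group to be infinite. One is led to the following question:
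\begin{itemize}
\item Does the vanishing of all the Chern classes restrict the fundamental group of a closed symplectic manifold? In particular, can such a manifold be simply connected?
\end{itemize}

Several weaker conditions are known to be flexible. Gompf \cite{Go} realized every finitely presented group by a closed symplectic four-manifold, and Fine and Panov \cite{FP} did so in dimension six with $c_1=0$. Other six-manifolds with $c_1=0$ were built by Akhmedov \cite{Ak} and by Baldridge and Kirk \cite{BK}. Halic \cite{Ha} showed that the Chern \emph{numbers} of simply connected symplectic six-manifolds obey only the classical congruences. None of these results controls all the Chern \emph{classes} together with the fundamental group. To our knowledge, the question above was open even for the trivial group. Our main result answers it.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely presented group and let $n\ge 14$. There is a closed connected symplectic manifold $(M,\Omega)$ of dimension $2n$ such that:
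\begin{enumerate}[(a)]
\item $\pi_1(M)\cong G$;
\item $TM$ is trivial as a symplectic, or equivalently as a complex, vector bundle.
\end{enumerate}
\end{theorem}

\begin{corollary}
In every even dimension at least $28$ there is a closed, simply connected, parallelizable symplectic manifold all of whose integral Chern classes vanish.
\end{corollary}

One feature of flat manifolds survives in these examples. Recall that a closed manifold has \emph{zero minimal volume} if it carries metrics of arbitrarily small volume with sectional curvature in $[-1,1]$.

\begin{theorem}\label{thm:minvol}
The manifolds constructed for Theorem \ref{thm:main} have zero minimal volume. In particular, there are closed simply connected symplectic manifolds with zero minimal volume.
\end{theorem}

We do not claim that the bound on the dimension is optimal. Our method says nothing about the dimensions from $6$ to $26$.

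The starting point is a flat symplectic torus bundle over a symplectic four-manifold $X$. The associated flat vector bundle can have non-zero first Chern class, and we arrange that it cancels the tangent bundle of $X$. The total space then has a large fundamental group, which contains the lattice of the fiber and surjects onto the holonomy group. To kill both, we cut the total space along three hypersurfaces and reglue it by symplectomorphisms which mix the base and the fiber. Their differentials are unipotent, so the tangent bundle stays trivial.

The paper is organized as follows. Section \ref{sec:surfaces} constructs three surfaces with flat symplectic vector bundles which cancel their tangent bundles. Section \ref{sec:four} builds $X$ from a symplectic submanifold of the product of these surfaces. Section \ref{sec:reglue} describes the regluing and proves the two theorems.

\medskip
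{\bf Earlier work used.} The submanifold of Section \ref{sec:four} is a smooth variant of the varieties of Dimca, Papadima and Suciu \cite{DPS}. The surgeries we perform on it are Luttinger surgeries \cite{Lu}, in the form given by Auroux, Donaldson and Katzarkov \cite{ADK}. Fintushel, Park and Stern \cite{FPS} used such surgeries to kill loops in products of surfaces. The cyclic argument in Lemma \ref{lem:collapse} is of the kind which makes the three-generator version of Higman's group trivial \cite{Hi}. Encoding relations by curves on a surface, with handles added where they are needed, is a standard device going back at least to Gompf \cite{Go}. Finally, McDuff \cite{Mc} and Kotschick \cite{Ko} used diffeomorphisms of the reduced space to compensate for the linear variation of Duistermaat and Heckman \cite{DH}. This is also how we make the fiber circles contractible (see Remark \ref{rem:DH}).

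\section{Flat symplectic bundles over surfaces}\label{sec:surfaces}

All surfaces are compact, connected and oriented, and carry area forms. By a {\bf flat bundle} $E$ of rank $2k$ we mean a flat symplectic vector bundle with structure group $\Sp(2k,\Z)$. We always take $k\ge4$.

Let $(x,y)$ be the first pair of symplectic coordinates on $\R^{2k}$. We write $U\in\Sp(2k,\Z)$ for the transvection which sends $(x,y)$ to $(x+y,y)$ and fixes the other coordinates. The group $\Sp(2k,\Z)$ is finitely generated and perfect, it is normally generated by $U$, and it acts transitively on primitive vectors.

The goal of this section is to construct three surfaces $\Sigma_i$ with flat bundles $E_i$ such that $T\Sigma_i\oplus E_i$ is trivial. They come with many curves along which we will later do surgery.

\subsection{Framings and Chern numbers}

A {\bf framing} of a symplectic vector bundle is a symplectic trivialization. Let $E$ be a flat bundle over a surface $\Sigma$. An embedded closed curve $\gamma$ has an annular neighborhood with coordinates $(r,\theta)$, $\theta\in\R/\Z$, and area form $\d r\wedge\d\theta$. In the following two cases $T\Sigma\oplus E$ has a {\bf standard framing} over this annulus.
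\begin{itemize}
\item If $\gamma$ has trivial holonomy, we use $\partial_r,\partial_\theta$ and a parallel frame of $E$.
\item If $\gamma$ has holonomy $U^{\pm1}$, we choose the coordinates so that $E$ is given by the identification $(\theta,x,y)\sim(\theta+1,x+y,y)$. We use the frame dual to
\begin{equation}\label{eq:coframe}
\d r,\quad \d\theta,\quad \xi:=\d x-\theta\,\d y,\quad \d y
\end{equation}
and to the differentials of the remaining fiber coordinates.
\end{itemize}

Given a framing of $T\Sigma\oplus E$, the {\bf index} of $\gamma$ is the element of $\pi_1\Sp(2k+2,\R)=\Z$ obtained by comparing it with the standard one. Multiplying the framing by a map $u:\Sigma\to S^1\subset\Sp(2k+2,\R)$ changes the index by the degree of $u|_\gamma$.

We need two flat bundles over closed surfaces. Adding a trivial summand, we regard each of them as having any rank $2k\ge8$.

\begin{example}\label{ex:A}
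Let $\mathcal O$ be a maximal order in an indefinite quaternion division algebra over $\Q$. A torsion-free subgroup of finite index in its group of norm one units is the fundamental group of a closed hyperbolic surface $F$. Passing to a cover, we may assume that $F$ has genus $g\ge4$.

This group acts on $\mathcal O\cong\Z^4$ by multiplication and preserves a unimodular alternating form, namely the principal polarization of \cite[Ch.~43]{Vo}. As a symplectic representation, $\mathcal O\otimes\R$ is the sum of two copies of the standard representation of $\SL(2,\R)$. For a suitable orientation of $F$, each copy has Euler number $g-1$. The sum of two copies of $\mathcal O$ therefore gives a flat bundle of rank $8$ over $F$ with $c_1=4g-4$.
\end{example}

\begin{example}\label{ex:B}
Meyer \cite{Me} proved that there is a bundle of genus three surfaces over a closed surface $F'$ whose total space has signature $4$. Up to sign, the signature is four times the first Chern number of the flat bundle formed by the first cohomology groups of the fibers \cite{At}. Hence $F'$ carries a flat bundle with $c_1=\pm1$.
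\end{example}

Now let $P$ be a surface with two boundary circles $c$ and $c'$. Let $E$ be a flat bundle over $P$ with holonomy $U^{\pm1}$ along $c$ and trivial holonomy along $c'$. Fill in $c'$ with a disc. We denote by $e(P)\in\Z$ the first Chern number of the sum of the tangent bundle and $E$ over the resulting surface, relative to the standard framing along $c$. The connected sum with a closed surface $Z$ of genus $h$, carrying a flat bundle $E_Z$, satisfies
\begin{equation}\label{eq:sum}
e(P\#Z)=e(P)+c_1(E_Z)-2h .
\end{equation}

\subsection{Surfaces with prescribed Chern number}

By a {\bf handle} we mean a one-holed torus with trivial holonomy, together with two simple closed curves $a,b$ in it which meet once. Taking the connected sum with a torus, and then killing $a$ and $b$, does not change the fundamental group of a surface. One can remove a double point of an immersed curve by adding a handle at that point and letting one branch run over it. We call this {\bf bridging} the double point.

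\begin{proposition}\label{prop:P}
Fix $k\ge4$ and a sign $\pm$. There is a number $\nu$ such that, for every $m\in\Z$, there is a pair $(P,E)$ as above with $e(P)=m$ and with holonomy group $\Sp(2k,\Z)$, together with finitely many simple closed curves in the interior of $P$ satisfying:
\begin{enumerate}[(i)]
\item each curve has trivial holonomy;
\item the curves, together with $c$, normally generate $\pi_1(P)$;
\item the curves form a basis of the first homology of the closed surface $\widehat P$ obtained by filling in $c$ and $c'$;
\item the curves can be divided into at most $\nu$ families, each consisting of pairwise disjoint curves.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\Sp(2k,\Z)$ is perfect and finitely generated, there is a pair $(P_0,E)$ with the required boundary holonomies and with full holonomy group. Taking the connected sum with $F'$ if necessary, we may assume that $e(P_0)\equiv m$ modulo $2$. So only two choices of $P_0$ are involved.

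We will take the connected sum of $P_0$ with $N\ge1$ copies of $F\#\T^2$ and with some further tori. By \eqref{eq:sum}, each copy of $F\#\T^2$ raises $e$ by $2g-6>0$, and each torus lowers $e$ by $2$.

\smallskip
1) Add the first copy of $F\#\T^2$, and remove a disc $d$ in which the other copies will be placed. Call the result $P_1$. Choose standard loops $g_1,\dots,g_{2h}$ for its $h$ one-holed tori, including standard generators for the copy of $F$. The holonomy is onto and $U$ is a normal generator. Hence there are elements $w_j$ in the normal closure of $c$ in $\pi_1(P_1)$ such that $g_jw_j^{-1}$ has trivial holonomy.

Represent each $g_jw_j^{-1}$ by an immersed curve whose double points lie outside the copy of $F\#\T^2$, and bridge its double points. We keep the resulting simple curves and the curves $a,b$ of all the bridges. If these curves and $c$ are killed, then every $g_j$ is killed. This step does not depend on $N$.

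\smallskip
2) Place the other $N-1$ copies in a row inside $d$. For $1\le l<N$, choose a subsurface $C_l$ which is the boundary connected sum of the punctured copies number $l$ and $l+1$. Do this so that $C_l\cap C_{l'}=\emptyset$ for $|l-l'|\ge2$, and glue in the flat bundles so that corresponding loops of the two copies have the same holonomy in $C_l$.

Let $\alpha$ be one of the $2g$ standard generators of the punctured surface $F$, with copies $\alpha_l$ and $\alpha_{l+1}$ in $C_l$. These are simple loops which meet only at the base point. So $\alpha_l\alpha_{l+1}^{-1}$ is represented by a curve with at most one double point. Regarding the torus summand of copy $l+1$ as a disc, move the double point into this disc, and then use that torus to bridge it.

We keep these $2g$ curves for each $l$, and the curves $a,b$ of these tori. Killing them kills the generators of each copy in turn. They fall into $4g+2$ families of disjoint curves: one for each $\alpha$ and each parity of $l$, one for the curves $a$, and one for the curves $b$.

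\smallskip
3) Choose $N$ so large that $e\ge m$. Then add tori away from all the curves until $e=m$, and keep their curves $a,b$. These make two more families.

\smallskip
Properties (i), (ii) and (iv) hold by construction. By (ii) the curves generate $H_1(\widehat P;\Z)$. Their number is twice the genus, so (iii) follows.
\end{proof}

\subsection{A surface presenting the group}

\begin{lemma}\label{lem:SG}
For every finitely presented group $G$ there is a surface $S_G$ with one boundary circle, a framing of $TS_G$, and finitely many non-separating simple closed curves of index zero, such that the quotient of $\pi_1(S_G)$ by these curves is $G$. The boundary circle is trivial in this quotient.
\end{lemma}

\begin{proof}
Suppose that $G$ has $h$ generators. Start with a surface of genus $h$ with one boundary circle and standard curves $a_j,b_j$. Killing the $a_j$ kills the boundary and leaves the free group on the $b_j$. Represent each relator by an immersed curve with at least one double point, and bridge all its double points. This gives simple curves, which are non-separating because they run once over a bridge.

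Keep these curves, the $a_j$, and the two curves of each bridge. They present $G$. Choose a framing for which the $a_j$ and the curves of the bridges have index zero.

It remains to correct the index of a relator curve $\gamma$. Attach a new handle at the boundary, extend the framing so that its curves $a,b$ have index zero, and keep these two curves as well. Replace $\gamma$ by a band sum $\gamma'$ of $\gamma$ and $a$. The quotient group is unchanged, and $\gamma'$ is non-separating.

The curves $\gamma,a,\gamma'$ bound a pair of pants. By the Poincar\'e--Hopf theorem the indices of $\gamma$ and $\gamma'$ differ by $\pm1$, and the sign is determined by the side of $\gamma$ from which the band leaves. Both sides are available, because $\gamma$ is non-separating. After finitely many such steps all the indices vanish.
\end{proof}

\subsection{The three surfaces}\label{ssec:three}

From now on $i\in\Z/3$. Write $n=2+k_1+k_2+k_3$ with all $k_i\ge4$. Let $\nu$ be a constant which works in Proposition \ref{prop:P} for these three ranks and both signs. Let $\nu_G$ be the number of curves in Lemma \ref{lem:SG}, and put $q=2\nu+\nu_G+2$.

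Let $R_i^\pm$ be the following surfaces, each with one boundary circle and with trivial holonomy:
\begin{itemize}
\item $R_i^-$ is the boundary connected sum of two handles;
\item $R_i^+$ is the boundary connected sum of $q+2$ handles, one more one-holed torus $T_i$ and, for $i=1$ only, the surface $S_G$.
\end{itemize}
We regard the summands as disjoint subsurfaces of the interior. The $q+4$ handles just listed, which do not include $T_i$, are called {\bf control handles}. Their curves $a$ are called {\bf control curves}.

Let $P_i^\pm$ be given by Proposition \ref{prop:P} for the rank $2k_i$, the sign $\pm$, and $m$ equal to twice the genus of $R_i^\pm$. Set
\[
\Sigma_i^\pm=P_i^\pm\cup_{c'}R_i^\pm,\qquad
\Sigma_i=\Sigma_i^-\cup_{c_i}\Sigma_i^+,\qquad
H_i=\overline{\Sigma_i\setminus T_i}.
\]
The closed surface $\Sigma_i$ carries a flat bundle $E_i$ whose holonomy along the separating curve $c_i$ is $U^{\pm1}$.

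The {\bf marked curves} in $H_i$ are the curves of $P_i^\pm$, the curves $a,b$ of the control handles and, for $i=1$, the curves of $S_G$. We divide them into $q$ {\bf multicurves}, that is, families of disjoint curves, some of which may be empty. We use the families of Proposition \ref{prop:P}(iv), the single curves of $S_G$, the family of all control curves, and the family $\mathbf b_i$ of the curves $b$ of all control handles. Each multicurve is homologically independent, so its complement in $H_i$ is connected. Finally, we fix a thin open annulus $A_i$ around $c_i$, disjoint from the marked curves, with coordinates $(r_i,\theta_i)$ as in \eqref{eq:coframe}.

\begin{lemma}\label{lem:three}
The surfaces $\Sigma_i$ have the following properties.
\begin{enumerate}[(i)]
\item $T\Sigma_i\oplus E_i$ has a framing which is standard over $A_i$, for which every marked curve has index zero, and whose restriction to $T_i\subset\T^2$ is homotopic to the constant framing.
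\item The quotient of $\pi_1(H_i)$ by $c_i$ and the marked curves is trivial for $i=2,3$. For $i=1$ it is generated by the image of $\pi_1(S_G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:sum} and the choice of $m$, the standard framing along $c_i$ extends over each of $\Sigma_i^\pm$. Multiplying by maps to $S^1$ which are constant on $A_i$, we can prescribe the indices on a basis of $H_1(\Sigma_i;\Z)$ made of simple curves with trivial holonomy. We use the curves of Proposition \ref{prop:P}(iii) and standard bases of the summands of $R_i^\pm$. On $S_G$ we match the framing of Lemma \ref{lem:SG}, and on all other basis curves we prescribe index zero. This proves (i). Part (ii) follows from Proposition \ref{prop:P}(ii) and van Kampen's theorem.
\end{proof}

\section{The four-dimensional base}\label{sec:four}

In this section we assemble the three surfaces into a four-manifold. The following statement collects everything that will be used later.

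\begin{theorem}\label{thm:base}
There is a closed connected symplectic four-manifold $(X,\omega_X)$ with a flat bundle $E=E_1\oplus E_2\oplus E_3$, where $E_i$ has rank $2k_i$, with the following properties.
\begin{enumerate}[(a)]
\item $X$ contains open subsets $N_i=A_i\times D_i$, which are symplectic products with closed surfaces $D_i$. For $j\neq i$ we have $A_j\subset D_i$ and $N_i\cap N_j=A_i\times A_j$, while $N_1\cap N_2\cap N_3=\emptyset$. Over $N_i$, the bundle $E_i$ is pulled back from $A_i$ and the other two summands are pulled back from $D_i$. The hypersurface $Y_i=c_i\times D_i$ separates $X$ into two connected parts $X_i^\pm$.
\item $TX\oplus E\oplus\R^2$ has a framing which, over $N_i$, is the sum of the standard framing of $TA_i\oplus E_i$ and a framing pulled back from $D_i$.
\item There are smooth maps $B_i:D_i\to\R/\Z$, vanishing on the annuli $A_j\subset D_i$, and a closed $2$-form $\eta$ on $X$ such that $\eta=\d\theta_i\wedge\d B_i$ on $N_i$.
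\item Let $X^\circ=X\setminus\bigcup_i(c_i\times\supp B_i)$. There is a loop $\delta_i\subset D_i$, on which $B_i$ has degree one, whose copies in $N_i$ on both sides of $Y_i$ are contractible in $X^\circ$. Moreover, $E_i$ has holonomy group $\Sp(2k_i,\Z)$ over each of $X^\circ\cap X_i^\pm$.
\item $\pi_1(X)/\ncl{c_1,c_2,c_3}\cong G$.
\end{enumerate}
\end{theorem}

The rest of the section is devoted to the proof. We shrink the annuli $A_i$ whenever it is convenient.

\subsection{A submanifold of the triple product}

Identify $T_i$, with its area form, with the complement in $\T^2=\R^2/\Z^2$ of the open disc of radius $1/20$ around $0$. Choose a smooth map $f_i:\Sigma_i\to\T^2$ such that:
\begin{itemize}
\item $f_i(H_i)=0$;
\item $f_i$ is an orientation preserving diffeomorphism from $\Sigma_i\setminus H_i$ to $\T^2\setminus\{0\}$;
\item on $T_i$, the map $f_i$ is radial in the disc of radius $1/10$ and is the identity outside it.
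\end{itemize}
Put $z_0=(1/10,0)$ and
\[
W=\{(p_1,p_2,p_3)\in\Sigma_1\times\Sigma_2\times\Sigma_3:\ f_1(p_1)+f_2(p_2)+f_3(p_3)=z_0\}.
\]

The Poisson bracket of the two components of $f_1+f_2+f_3$ is the sum of the Jacobians of the $f_i$. It is positive along $W$, because at least one $p_i$ lies outside $H_i$. Hence $W$ is a closed symplectic four-manifold, and the Hamiltonian vector fields of the two components trivialize its symplectic normal bundle. Writing $E_i$ also for its pullback to $W$, we get
\begin{equation}\label{eq:TW}
TW\oplus E\oplus\R^2\cong\bigoplus_i\,(T\Sigma_i\oplus E_i).
\end{equation}
We frame this bundle using Lemma \ref{lem:three}(i).

The part of $W$ where $p_i\in H_i$ is a symplectic product
\[
W_i=H_i\times D_i,\qquad D_i=\{f_{i+1}(p_{i+1})+f_{i+2}(p_{i+2})=z_0\}.
\]
The closed surface $D_i$ contains disjoint copies of $H_{i+1}$ and $H_{i+2}$, and $f_{i+1}$ identifies their complement with $\T^2\setminus\{0,z_0\}$. We have
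\begin{equation}\label{eq:corners}
W_i\cap W_{i+1}=H_i\times H_{i+1},\qquad W_1\cap W_2\cap W_3=\emptyset .
\end{equation}
Let $\delta_i,\delta_i'\subset D_i$ be the two coordinate circles through $(1/2,1/2)$.

Let $\lambda_i:[0,1]\to T_i$ be the path with $f_i(\lambda_i(s))=sz_0$. It starts at a point $h_i\in\partial H_i$. The triangle
\[
\Delta=\{(\lambda_1(s_1),\lambda_2(s_2),\lambda_3(s_3)):\ s_i\ge0,\ s_1+s_2+s_3=1\}\subset W
\]
has a vertex $(h_i,h_{i+1})$ in each $H_i\times H_{i+1}$. Its edge $s_i=0$ has the form $\{h_i\}\times\ell_i\subset W_i$, where $\ell_i\subset D_i$ is an arc from $h_{i+1}$ to $h_{i+2}$ which misses $\delta_i\cup\delta_i'$. We use the contractible set $\Delta$ as base point. Through $H_i\times\ell_i$, the group $\pi_1(H_i,h_i)$ then has a well-defined image in $\pi_1(W)$.

\begin{lemma}\label{lem:gen}
The manifold $W$ is connected. Its fundamental group is generated by the images of the groups $\pi_1(H_i)$ and by loops freely homotopic to the curves $\delta_i,\delta_i'$.
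\end{lemma}

\begin{proof}
The complement $W'$ of $W_1\cup W_2\cup W_3$ is the connected manifold
\[
\{(z_1,z_2,z_3)\in(\T^2\setminus\{0\})^3:\ z_1+z_2+z_3=z_0\}.
\]
Let $O$ be the neighborhood of $\bigcup W_i$ on which some $f_i(p_i)$ lies in a very small disc around $0$. Both $O$ and $O\cap W'$ are connected, so $W$ is connected.

We claim that $\pi_1(O\cap W')\to\pi_1(W')$ is onto. Take a base point $(s,s,z_0-2s)$ with $s$ very small. Every loop in $W'$ can be moved off the codimension two set $z_1=z_0$. On the complement of this set, $z_1$ is a fiber bundle over $\T^2\setminus\{0,z_0\}$. The fiber through the base point lies in $O$. Every loop in the base can be made to avoid $z_0-s$, and then it lifts to $O$ by setting $z_2=s$. This proves the claim.

By van Kampen's theorem, $\pi_1(\bigcup W_i)\to\pi_1(W)$ is onto. By \eqref{eq:corners}, the first group is generated by the groups $\pi_1(H_i)\times\pi_1(D_i)$ and by the loop $\partial\Delta$, which is contractible in $W$. Finally, $\pi_1(D_i)$ is generated by $\pi_1(H_{i+1})$, $\pi_1(H_{i+2})$ and two loops freely homotopic to $\delta_i$ and $\delta_i'$.
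\end{proof}

\subsection{Twisting}

We assign a multicurve in $D_i$ to each control handle of $H_i$:
\begin{itemize}
\item the two control handles in $\Sigma_i^-$ get $\delta_i$ and $\delta_i'$;
\item two of the control handles in $\Sigma_i^+$ also get $\delta_i$ and $\delta_i'$;
\item the remaining $q$ control handles get the $q$ multicurves of $H_{i+1}\subset D_i$.
\end{itemize}
Let $a$ be a control curve and let $\gamma$ be a component of the multicurve assigned to it. We call $\gamma$ a {\bf twisting curve}. Consider the box $A(a)\times A(\gamma)\subset W_i$, a product of thin annuli around $a$ and $\gamma$. Cut it along $a\times A(\gamma)$, and reglue it by the identity of $a$ times the area preserving Dehn twist
\[
\tau(u,\phi)=(u,\phi+\chi(u))
\]
of $A(\gamma)$, where $\chi$ increases from $0$ to $1$. This is a Luttinger surgery on the torus $a\times\gamma$. The bundle $E$ has trivial holonomy over the box, and we reglue it by the identity.

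By \eqref{eq:corners}, the boxes are pairwise disjoint. They are also disjoint from $\Delta$, from the sets $H_i\times\ell_i$, and from the sets $N_i=A_i\times D_i$. We let $(X,\omega_X)$ be the result of all these surgeries.

\begin{proof}[Proof of Theorem \ref{thm:base}\,(a) and (b)]
Both statements hold for $W$ with the framing \eqref{eq:TW}, and (a) is not affected by the surgeries. For (b) it is enough to modify the framing near each box.

Near a box, the given framing differs from the coordinate framing by a map $\kappa$ to a symplectic group. This map has degree zero along $\gamma$. If $\gamma\subset H_{i+1}$, this is because $\gamma$ has index zero and the other two coordinates are constant along it. If $\gamma$ is $\delta_i$ or $\delta_i'$, then along $\gamma$ the coordinate framing is constant in the flat coordinates of $T_{i+1}\times T_{i+2}$, and we use the last assertion of Lemma \ref{lem:three}(i).

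Since $\pi_2$ of a Lie group vanishes, we can homotope the framing near the box so that $\kappa$ depends only on the angular coordinate of $a$. After the surgery, the bundle is the trivial bundle reglued by the conjugate of $\d\tau$ by $\kappa$. The matrix $\d\tau$ is unipotent, with off-diagonal entry $\chi'(u)$. Scaling this entry to zero is a compactly supported homotopy from the gluing map to the identity. So the framing extends over the new box.
\end{proof}

Let $K_i\subset D_i$ be an open one-holed torus containing the closures of $A(\delta_i)$ and $A(\delta_i')$, and disjoint from $H_{i+1}$, $H_{i+2}$ and $\ell_i$. Let $B_i:D_i\to\R/\Z$ be supported in $A(\delta_i')$ and have degree one along $\delta_i$.

\begin{proof}[Proof of Theorem \ref{thm:base}\,(c)]
The surgeries turn $\mathrm{int}(H_i)\times K_i$ into an open set $Q_i\subset X$, which is a bundle with fiber $K_i$ and is disjoint from $N_j$ for $j\ne i$. Consider the exact sequence, with real coefficients,
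\[
H^2_c(Q_i)\longrightarrow H^2_c(c_i\times K_i)\longrightarrow H^3_c(Q_i\setminus Y_i)\cong H_1(Q_i\setminus Y_i).
\]
The class of $\d\theta_i\wedge\d B_i$ is Poincar\'e dual to $\pm\delta_i'$. The second map sends it to the difference of the copies of $\delta_i'$ on the two sides of $Y_i$.

On each side, the Dehn twist along $\delta_i'$ occurs as a monodromy, and it sends $[\delta_i]$ to $[\delta_i]\pm[\delta_i']$. So both copies of $\delta_i'$ are null-homologous, and the class extends to a compactly supported closed form $\eta_i$ on $Q_i$. After adding an exact form with compact support, $\eta_i=\d\theta_i\wedge\d B_i$ on $N_i$. We take $\eta=\eta_1+\eta_2+\eta_3$.
\end{proof}

\subsection{The fundamental group}

The next lemma is the reason for using three surfaces. It depends on the triangle $\Delta$, which allows us to compare relations coming from the three sets $H_i\times H_{i+1}$.

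\begin{lemma}\label{lem:collapse}
Every twisting curve, taken next to its box, is contractible in $X^\circ$.
\end{lemma}

\begin{proof}
The surgeries turn $H_i\times H_{i+1}$ into a bundle over $H_i$ with fiber $H_{i+1}$ and section $H_i\times\{h_{i+1}\}$. Crossing a control curve acts on the fiber by the twist along the part of its multicurve which lies in $H_{i+1}$. These three bundles, the sets $H_i\times\ell_i$ and the triangle $\Delta$ all lie in $X^\circ$. Let $\Pi_i\subset\pi_1(X^\circ)$ be the image of $\pi_1(H_i)$.

Join the control handles of $H_i$ to $h_i$ by arcs lying outside the control handles. For the $j$-th control handle we get elements $a_{ij},b_{ij}\in\Pi_i$. The loop $a_{ij}$ can be pushed off all the control curves, so
\begin{equation}\label{eq:rel1}
a_{ij}\ \text{commutes with}\ \Pi_{i+1}.
\end{equation}
Let $v_i$ be the loop $b$ of the control handle to which $\mathbf b_{i+1}$ is assigned. Its monodromy is the twist along $\mathbf b_{i+1}$ or its inverse, so
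\begin{equation}\label{eq:rel2}
v_i\,a_{i+1,j}\,v_i^{-1}=a_{i+1,j}\,b_{i+1,j}^{\pm1}\qquad\text{for all } j.
\end{equation}

Fix an element $w=a_{i+2,l}$. By \eqref{eq:rel1} for the index $i+2$, it commutes with $v_i\in\Pi_i$. By \eqref{eq:rel1} for the index $i+1$, it commutes with every $a_{i+1,j}$. Then \eqref{eq:rel2} shows that $w$ commutes with every $b_{i+1,j}$, and in particular with $v_{i+1}$. Now \eqref{eq:rel2} for the index $i+1$ gives $b_{i+2,l}=1$. Since $i$ and $l$ were arbitrary, all the $b_{ij}$ are trivial.

Let $\gamma$ be a twisting curve assigned to a control handle of $H_i$ with curves $a,b$. Put $D_i'=D_i\setminus H_{i+2}$. The surgeries turn $b\times D_i'$ into the mapping torus of the twist along the multicurve of this handle, and this mapping torus lies in $X^\circ$. We have just seen that its section $b\times\{h_{i+1}\}$ is contractible in $X^\circ$. So every loop in $D_i'$ based at $h_{i+1}$ has the same class in $\pi_1(X^\circ)$ as its image under the twist.

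The multicurve has connected complement. Hence there is such a loop which crosses $\gamma$ once and misses the other components. The twist multiplies this loop by a conjugate of $\gamma^{\pm1}$. Therefore $\gamma$ is contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:base}\,(d) and (e)]
On each side of $c_i$ there is a control handle with twisting curve $\delta_i$. Join its box to $A_i$ by a path in $H_i$ which stays on that side and crosses no control curve. Sliding $\delta_i$ along this path and applying Lemma \ref{lem:collapse}, we get the first assertion of (d). The second holds because $X^\circ$ contains $P_i^\pm\times\{h_{i+1}\}$.

For (e), note that the boundary of a box is a three-torus. Its fundamental group is generated by $a$, $\gamma$ and a meridian $\mu$. Filling in the old box kills $\mu$, while filling in the new box kills $\mu\gamma^{\pm1}$. So $\pi_1(W)$ and $\pi_1(X)$ have the same quotient by the twisting curves. By Lemma \ref{lem:collapse}, this quotient is $\pi_1(X)$ itself.

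Thus $\pi_1(X)/\ncl{c_1,c_2,c_3}$ is the quotient $G'$ of $\pi_1(W)$ by all the marked curves and all the curves $c_i,\delta_i,\delta_i'$. By Lemmas \ref{lem:gen}, \ref{lem:three}(ii) and \ref{lem:SG}, the inclusion of $S_G$ induces a surjection $G\to G'$. Projecting $W$ to $\Sigma_1$ and collapsing the complement of $S_G$ gives a homomorphism $G'\to G$, which is a left inverse. Hence $G'\cong G$.
\end{proof}

\section{Regluing the torus bundle}\label{sec:reglue}

Let $X$ be as in Theorem \ref{thm:base}, and let $p:M_0\to X$ be the quotient of $E$ by its lattice. This is a torus bundle of total dimension $2n$. The flat connection extends the symplectic form of the fibers to a closed form $\omega_E$ on $M_0$.

Fix $\eps>0$ so small that $\omega_X+s\eps\eta$ is non-degenerate for all $s\in[0,1]$. Then
\[
\Omega_s=p^*(\omega_X+s\eps\eta)+\eps\,\omega_E
\]
is symplectic for these values of $s$. In this section we modify $(M_0,\Omega_1)$ to obtain the manifold of Theorem \ref{thm:main}.

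\subsection{The gluing maps}

Over $N_i$ we use the coordinates $(r,\theta)$ on $A_i$ and the first two fiber coordinates $(x,y)$ of $E_i$. They are defined modulo the transformations
\begin{align*}
t_x(\theta,x,y)&=(\theta,x+1,y),\\
t_y(\theta,x,y)&=(\theta,x,y+1),\\
t_\theta(\theta,x,y)&=(\theta+1,x+y,y).
\end{align*}
By Theorem \ref{thm:base}(a), $p^{-1}(N_i)$ is the product of the four-manifold with these coordinates and a torus bundle over $D_i$. We have
\[
\Omega_s=\d r\wedge\d\theta+s\eps\,\d\theta\wedge\d B_i+\eps\,\d x\wedge\d y+\Omega',
\]
where $\Omega'$ is pulled back from the second factor.

Define $\Phi_i$ to be the identity on the second factor, and on the first by
\begin{equation}\label{eq:Phi}
\Phi_i(r,\theta,x,y)=\Big(r,\ \theta+y,\ x+\frac{y(y-1)}2+B_i-\frac r\eps,\ y\Big).
\end{equation}

\begin{lemma}\label{lem:Phi}
The map $\Phi_i$ is a symplectomorphism of $(p^{-1}(N_i),\Omega_1)$. For $i\ne j$, the maps $\Phi_i$ and $\Phi_j$ commute over $N_i\cap N_j$.
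\end{lemma}

\begin{proof}
Formula \eqref{eq:Phi} commutes with $t_x$ and $t_\theta$, and it satisfies
\begin{equation}\label{eq:conj}
\Phi_i\circ t_y=t_y\circ t_\theta\circ\Phi_i .
\end{equation}
So it defines a diffeomorphism of the quotient. Moreover,
\[
\Phi_i^*\Omega_1-\Omega_1=\d r\wedge\d y+\eps\,\d y\wedge\d B_i+(\eps\,\d B_i-\d r)\wedge\d y=0 .
\]
Over $N_i\cap N_j=A_i\times A_j$ both $B_i$ and $B_j$ vanish. There the two maps involve disjoint sets of coordinates, so they commute.
\end{proof}

Cut $M_0$ along the three hypersurfaces $p^{-1}(Y_i)$. Reglue it using $\Phi_i$ as the transition map from the side $X_i^+$ to the side $X_i^-$. Each $\Phi_i$ preserves $r_i$ and the projection to $D_i$. Hence it preserves all three hypersurfaces, their collars and their sides. Where two hypersurfaces meet, the cocycle condition holds by Lemma \ref{lem:Phi}, and the three never meet at once. We obtain a closed symplectic manifold $(M,\Omega)$ of dimension $2n$.

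\begin{remark}\label{rem:DH}
Translation in $x$ is a free symplectic circle action on the reglued collar, with circle-valued moment map $\eps y$. The term $B_i$ in \eqref{eq:Phi} changes its Euler class by the class dual to the torus $c_i\times\delta_i'$. By the Duistermaat--Heckman theorem, the class of the reduced symplectic form then varies linearly in $y$ in this direction. The term $\theta+y$ makes the reduced space come back by a fibered Dehn twist. Thanks to $\eta$, this twist shifts the symplectic class by exactly the required amount.
\end{remark}

\subsection{The tangent bundle}

\begin{proof}[Proof of Theorem \ref{thm:main}\,(b)]
The flat connection identifies $TM_0$ with $p^*(TX\oplus E)$. In the coframe \eqref{eq:coframe}, formula \eqref{eq:Phi} gives
\[
\Phi_i^*\d\theta=\d\theta+\d y,\qquad
\Phi_i^*\xi=\xi-\tfrac12\,\d y-\tfrac1\eps\,\d r+\d B_i .
\]
The forms $\d r$, $\d y$ and those coming from the second factor are preserved.

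For $s\in[0,1]$, let $L_{i,s}$ be the vector bundle automorphism covering $\Phi_i$ which preserves these last forms and satisfies
\[
L_{i,s}^*\d\theta=\d\theta+s\,\d y,\qquad
L_{i,s}^*\xi=\xi-\tfrac s2\,\d y-\tfrac s\eps\,\d r+s^2\,\d B_i .
\]
Since $\d x\wedge\d y=\xi\wedge\d y$, we find
\[
L_{i,s}^*\Omega_s-\Omega_s=s\,\d r\wedge\d y+s^2\eps\,\d y\wedge\d B_i+(s^2\eps\,\d B_i-s\,\d r)\wedge\d y=0 .
\]
As in Lemma \ref{lem:Phi}, $L_{i,s}$ and $L_{j,s}$ commute on the overlaps. So gluing $(TM_0,\Omega_s)$ by these maps gives a continuous family of symplectic vector bundles over $M$. They are therefore all isomorphic. For $s=1$ we get $TM$.

For $s=0$, the gluing map is the identity in the standard framing of $TA_i\oplus E_i$, and it is the identity on the summands pulled back from $D_i$. It therefore preserves the framing of Theorem \ref{thm:base}(b), once the summand $E$ is rescaled by a constant. Hence $TM\oplus\R^2$ is trivial.

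Finally, a stably trivial complex vector bundle of rank $n$ over a manifold of dimension $2n$ is trivial, because $BU(n)\to BU$ is $(2n+1)$-connected.
\end{proof}

\subsection{The fundamental group}

Let $\overline X$ be obtained from $X$ by collapsing to a point each circle $c_i\times\{\mathrm{pt}\}\subset Y_i$. This also collapses each torus $Y_i\cap Y_j$. The map $\Phi_i$ moves base points only along these circles, so $p$ induces a continuous map $\bar p:M\to\overline X$.

The fibers of $\bar p$ are torus bundles over a point, a circle or a two-torus. In particular they are connected. It follows that $M$ is connected, and so are the parts $M_i^\pm$ lying over $X_i^\pm$.

\begin{lemma}\label{lem:fibers}
Every loop in a fiber of $\bar p$ is contractible in $M$.
\end{lemma}

\begin{proof}
By \eqref{eq:Phi}, $\Phi_i$ fixes the points of the zero section where $r=0$ and $B_i=0$. So the zero section defines a continuous map $X^\circ\to M$.

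\smallskip
1) Consider the loop in the zero section which lies over $\delta_i$ at $r=\theta=0$, on the side $M_i^+$. By Theorem \ref{thm:base}(d) it is contractible in $M$, and so is the corresponding loop on the side $M_i^-$. The map $\Phi_i$ sends the first loop to the graph $x=B_i$, $y=0$ over $\delta_i$. This graph is homotopic to the product of the second loop and the $x$-circle. Hence the $x$-circle of $E_i$ is contractible in $M$.

\smallskip
2) For $j\ne i$, the map $\Phi_j$ commutes with the translations by $E_i$. So the lattice of $E_i$ defines a local system over each of the connected sets $M_i^\pm$. Each of its vectors determines a loop in $M$, and the vectors with contractible loop form a local subsystem.

By step 1, this subsystem contains a primitive vector. By Theorem \ref{thm:base}(d), the holonomy group is $\Sp(2k_i,\Z)$, which is transitive on primitive vectors. So the subsystem is the whole lattice. This holds for every $i$. Hence every loop in a torus fiber of $p$, on any side of the cuts, is contractible in $M$.

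\smallskip
3) By \eqref{eq:conj}, over any point of $D_i$ the map $\Phi_i$ sends the $y$-circle to a loop which winds once around $c_i$. The $y$-circle is contractible by step 2, so this loop is contractible too.

\smallskip
The loops of steps 2 and 3 generate the fundamental groups of the fibers of $\bar p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,(a)]
The maps $M\to\overline X$ and $X\to\overline X$ are proper and have connected fibers. Each fiber has arbitrarily small saturated neighborhoods which deformation retract onto it. For such a map, a covering of the source which is trivial over every fiber descends to a covering of the target. So $\pi_1(\overline X)$ is the quotient of the fundamental group of the source by the loops in the fibers.

Applying this to both maps, and using Lemma \ref{lem:fibers} and Theorem \ref{thm:base}(e), we get
\[
\pi_1(M)\cong\pi_1(\overline X)\cong\pi_1(X)/\ncl{c_1,c_2,c_3}\cong G .\qedhere
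\]
\end{proof}

\subsection{Minimal volume}

\begin{proof}[Proof of Theorem \ref{thm:minvol}]
Cover $M$ by the reglued collar over $N_1$ and by the two components of the complement of a smaller closed collar. On the last two sets, the translations by $E_1$ define free local torus actions, which agree up to automorphisms of the torus. On the collar, translation in $x$ commutes with all three gluing maps and defines a free circle action. On the overlaps, this circle is a subgroup of the torus.

These local actions form a polarized $F$-structure in the sense of Cheeger and Gromov. By \cite{CG}, a closed manifold with such a structure has zero minimal volume.
\end{proof}

\end{document}
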